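\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\pa=\partial
\let\na=\nabla
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\sv{\mathsf v}
\def\sD{\mathsf D}
\def\Re{\operatorname{Re}}
\def\dv{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The sharp stability threshold for the 3D Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the stability threshold of the 3D Kolmogorov flow is $\nu^{3/2}$, where $\nu$ is the viscosity. Perturbations of size $c\nu^{3/2}$ in $H^2$ are stable, which improves the exponent $7/4$ of Li, Wei and Zhang. Conversely, for every $s$ there is a perturbation of size $C\nu^{3/2}$ in $H^s$ whose streamwise dependent part starts at size $e^{-c\nu^{-1/2}}$ and, at a time of order $\nu^{-1}$, is much larger than the whole initial perturbation.
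\end{abstract}

\section{Introduction}

Fix $k_f\in(0,1)$. On $\Omega=\T_{2\pi k_f}\times\T_{2\pi}\times\T_{2\pi k_f}$ we study the forced Navier-Stokes equations
\[
\pa_t\mathbf U-\nu\Delta\mathbf U+\mathbf U\cdot\na\mathbf U+\na P=(\nu\cos y,0,0),\qquad \dv\mathbf U=0,
\]
near the Kolmogorov flow $U^*=(\cos y,0,0)$. The perturbation $V=(v_1,v_2,v_3)=\mathbf U-U^*$ solves
\begin{equation}\label{NS}
\begin{gathered}
\pa_tV-\nu\Delta V+\cos y\,\pa_xV-\sin y\,v_2e_1+V\cdot\na V+\na P=0,\\
\dv V=0,\qquad V(0)=V_0.
\end{gathered}
\end{equation}
We write $P_0f$ for the average of $f$ in $x$, $f_{\neq}=f-P_0f$, and $\omega_2=\pa_zv_1-\pa_xv_3$.

The flow $U^*$ is linearly stable, but it is increasingly sensitive to finite perturbations as $\nu\to0$. The threshold problem \cite{Tre,BGM3} asks for the exponent $\beta$ such that perturbations much smaller than $\nu^\beta$ are stable, while some perturbations much larger than $\nu^\beta$ are not. In three dimensions the following bounds are known.
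\begin{itemize}
\item For the Couette flow, $\beta\le1$ in Gevrey classes \cite{BGM1}. In Sobolev spaces, $\beta\le\frac32$ was proved in \cite{BGM3} and $\beta\le1$ in \cite{WZ,CWZ}.
\item For the Kolmogorov flow, Li, Wei and Zhang \cite{LWZ} proved $\beta\le\frac74$ in $H^2$. To our knowledge this bound has not been improved.
\item The same exponent $\frac74$ was obtained for the plane Poiseuille flow \cite{CDLZ} and for the planar helical flow \cite{SW}.
\end{itemize}
For streamwise vortices in the plane Poiseuille flow, Chapman's formal asymptotics \cite{Cha} predict $\frac32$, and this value is conjectured in \cite{CDLZ}. The 2D Kolmogorov flow behaves differently: there the bound is $\frac13$ \cite{CJWZ}, improving on \cite{WZZ}.

Our first result lowers the exponent of \cite{LWZ} to $\frac32$ in the same space.

\begin{theorem}\label{thm:S}
There are $\nu_0,c,C>0$, depending only on $k_f$, such that if $0<\nu\le\nu_0$ and $\|V_0\|_{H^2}\le c\nu^{3/2}$, then the solution of \eqref{NS} is global and satisfies
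\begin{align*}
&e^{c\nu^{1/2}t}\big(\|\Delta(v_2)_{\neq}\|_{L^2}+\|\pa_x\omega_2\|_{L^2}+\nu^{3/4}\|V_{\neq}\|_{H^2}\big)\le C\|V_0\|_{H^2},\\
&\|v_2\|_{H^2}+\|P_0v_3\|_{H^1}+\nu\|V\|_{H^2}\le C\|V_0\|_{H^2}.
\end{align*}
\end{theorem}

Our second result shows that the size $c\nu^{3/2}$ is optimal up to the constant, however large the Sobolev index.

\begin{theorem}\label{thm:I}
For every $s\ge2$ there are $\nu_0,c,C>0$ with the following property. If $0<\nu\le\nu_0$, there is a smooth divergence-free $V_0$ with
\[
\|V_0\|_{H^s}\le C\nu^{3/2},\qquad \|(V_0)_{\neq}\|_{H^s}\le e^{-c\nu^{-1/2}},
\]
whose solution is smooth up to a time $t_*\in[c\nu^{-1},\nu^{-1}]$ and satisfies
\[
\|V_{\neq}(t_*)\|_{H^2}\ge c\nu^{17/12}.
\]
\end{theorem}

\noindent{\bf Some remarks:}
\begin{itemize}
\item[1.] The force in \cite{LWZ} has a general amplitude $\gamma$, which can be scaled out. In the variables of that paper our threshold is $\nu^2|\gamma|^{-1/2}$, in place of $\nu^{5/2}|\gamma|^{-3/4}$.
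\item[2.] In Theorem \ref{thm:I} the first estimate of Theorem \ref{thm:S} fails by an exponentially large factor, and $\|V_{\neq}(t_*)\|_{H^2}\gtrsim\nu^{-1/12}\|V_0\|_{H^s}$. This is what we mean by instability. We do not prove a departure of order one from $U^*$, and we do not claim that $\frac{17}{12}$ is optimal. Waleffe \cite{Wal} stresses that streak instability alone need not sustain turbulence.
\item[3.] The exponent agrees with Chapman's prediction for the Poiseuille flow. We do not treat that flow.
\end{itemize}

\section{Sketch of the proof and ideas}

\subsection{The exponent}
An $x$-independent perturbation consists of rolls $b=(0,b_2,b_3)$ and a streak $ue_1$. Rolls of size $\epsilon$ lift up a streak of size $\epsilon/\nu$. On the critical lines $y=0,\pi$, where the shear of $U^*$ vanishes, the streak drives an instability whose rate is comparable to its amplitude. This competes with the enhanced dissipation rate $\nu^{1/2}$. The two effects balance when $\epsilon\sim\nu^{3/2}$, in a layer of width
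\[
\ell=\nu^{1/4}.
\]

\subsection{Stability}
Until $t=\nu^{-3/4}$ the streak is small enough for the a priori estimate of \cite{LWZ}, and by then $V_{\neq}$ is exponentially small. The main task is therefore to linearize around $U=\cos y+u$ when $u\sim\nu^{1/2}$. The pressure sees $(v_2,v_3)$ only through $U_yv_2+U_zv_3$. This is the observation behind the good unknown $v_2+(U_z/U_y)v_3$ of Wei and Zhang \cite{WZ}, which is singular on the critical lines. We instead split off a field $\chi(-U_z,U_y)$ and let $\chi$ solve its own equation. The resulting system has regular coefficients, and its principal part is triangular.

\subsection{Instability}
For a suitable frozen streak, the limiting equations in the layer have a growing solution. A compactness argument turns this into an exponential dichotomy, uniformly in $\nu$. A streak generated by small data, however, is stable for a long initial period, and we must show that some perturbation survives this period with a usable unstable component. We embed the physical streaks in a holomorphic family, one member of which is unstable from the start. The two-constants theorem then transfers a lower bound from that member to a physical one. This use of subharmonicity is in the spirit of Herman \cite{Her}. Finally we pass to the nonlinear problem by differentiating many times in the amplitude of the perturbation, a variant of Grenier's high order expansions \cite{Gre}.

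Throughout, $\|\cdot\|$ is the $L^2$ norm, $\mathbb P$ is the Leray projection, and $\varrho=|\sin y|+\ell$. Constants may depend on $k_f$ but never on $\nu$. From Section 4 on, $\nu$ is small.

\section{Resolvent estimate of the linearized operator}

In this section functions depend only on $y$. For a number $\sigma\ge k_f^{-1}$ and $\iota\in\{0,1\}$, let
\[
\Delta=\pa_y^2-\sigma^2,\qquad\|f\|_j=\|(-\Delta)^{j/2}f\|,\qquad\mu=1+\iota\Delta^{-1},\qquad H=\cos y\,\mu.
\]
Thus $H$ is the Rayleigh operator for $\iota=1$ and pure transport for $\iota=0$. The symbol $\mu_n$ of $\mu$ lies in $[1-k_f^2,1]$. Estimates of the kind below appear in \cite{LWZ,IMM,CJWZ}. We prove the form we need by a bounded version of the commutator used in \cite{WZ2}.

\begin{lemma}\label{lem:M}
Let $|c|\le2$, $0<\rho\le3$ and $\rho^2\le4|1-c^2|$. Suppose that
\[
(\cos y-c\mu^{-1})q=G+\sin y\,h,
\]
where $h=0$ if $\iota=1$. There is $C_0\ge3$ such that for $N\ge C_0/\rho$ the multiplier $\phi_n=(1+n^2/N^2)^{-1/2}$ satisfies
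\[
E:=\rho^2\|\phi q\|^2+\|\phi\sin y\,q\|^2+\iota\|\phi q\|_{-1}^2\lesssim\|G\|\big(N\|\sin y\,q\|+\|q\|\big)+\|h\|_1^2.
\]
\end{lemma}

\begin{proof}
It suffices to bound $E$ by a multiple of
\[
I=\|G\|\big(N\|\sin y\,q\|+\|q\|\big)+\|h\|_1E^{1/2}+N^{-2}\|\phi q\|^2.
\]
Let $\psi(n)=N\arctan(n/N)$. Then $\psi'=\phi^2$, $n^2\phi_n^2\le n\psi(n)\lesssim n^2\phi_n$, $n\psi''(n)\le0$, and $N|\psi''|+N^2|\psi'''|\lesssim\phi^2$. Define a skew-adjoint operator on Fourier coefficients by
\[
(Aq)_n=\psi(n+\tfrac12)q_{n+1}-\psi(n-\tfrac12)q_{n-1}.
\]
Apply $\mu$ to the equation, pair with $Aq$ and take real parts. The term $cq$ drops out. With $s_n=\psi(n+\frac12)-\psi(n-\frac12)\sim\phi_n^2$, the left side is given by
\begin{align*}
&-2\Re\langle\mu\cos y\,q,Aq\rangle=\tfrac12\sum\mu_ns_n|q_{n+1}-q_{n-1}|^2+\sum\mathsf V_n|q_n|^2,\\
&\mathsf V_n=\tfrac12\mu_{n+1}\big(3\psi(n+\tfrac12)-\psi(n+\tfrac32)\big)-\tfrac12\mu_{n-1}\big(3\psi(n-\tfrac12)-\psi(n-\tfrac32)\big).
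\end{align*}
By Taylor's formula,
\[
\mathsf V_n=(\psi-\tfrac38\psi'')(n)\,(\mu_{n+1}-\mu_{n-1})+O(N^{-2}\phi_n^2)\ge\frac{\iota\,n^2\phi_n^2}{C(n^2+\sigma^2)^2}-CN^{-2}\phi_n^2.
\]
For the right side, write
\[
(Aq)_n=\psi(n)(q_{n+1}-q_{n-1})+\phi_n^2(\cos y\,q)_n+O(N^{-1}\phi_n^2)(|q_{n+1}|+|q_{n-1}|).
\]
Since $|q_{n+1}-q_{n-1}|=2|(\sin y\,q)_n|$, this gives $\|Aq\|\lesssim N\|\sin y\,q\|+\|q\|$. Commuting $\sin y$ through $\phi^2$, it also gives $|\langle\sin y\,h,Aq\rangle|\lesssim\|h\|_1E^{1/2}$. Hence
\[
\|\phi\sin y\,q\|^2+\iota\sum_{|n|\ge\sigma}\frac{\phi_n^2|q_n|^2}{n^2+\sigma^2}\lesssim I.
\]
If $\sigma\ge N$, the missing frequencies contribute at most $N^{-2}\|\phi q\|^2$. If $\sigma<N$, then $\phi_n\sim1$ for $|n|\le5\sigma$, and telescoping from $n$ to $n+2\lceil\sigma\rceil$ gives
\[
\sigma^{-2}\sum_{|n|<\sigma}|q_n|^2\lesssim\sigma^{-2}\sum_{\sigma\le n\le5\sigma}|q_n|^2+\sum_{|n|\le5\sigma}|q_{n+1}-q_{n-1}|^2.
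\]
So the last two terms of $E$ are $O(I)$. Finally, multiplying the equation by $\cos y+c$ gives
\[
(1-c^2)q=\sin^2y\,q+(\cos y+c)\big(G+\sin y\,h+c(\mu^{-1}-1)q\big).
\]
Pair this with $\phi^2q$. Since $\mu_n^{-1}-1\sim\iota(n^2+\sigma^2)^{-1}$, we obtain
\[
\rho^2\|\phi q\|^2\lesssim\|\phi\sin y\,q\|^2+\iota\|\phi q\|_{-1}^2+I\lesssim I.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:R}
Let $0<\nu\le1$, $c\in\R$, and $(H-c)f=G_0+G_1+\sin y\,h$, where $h=0$ if $\iota=1$. Then
\[
\nu^{1/6}\|\varrho^{1/3}f\|+\sigma^{1/2}\|\sin y\,f\|_{-1}+\iota\|f\|_{-1}\lesssim\cR,
\]
where $\cR=\nu^{1/2}\|f\|_1+\nu^{-1/4}\|G_0\|+\nu^{-1/2}\|G_1\|_{-1}+\|h\|_1$.
\end{proposition}

\begin{proof}
The operator $H$ is a self-adjoint contraction for $\langle f,g\rangle_*=\langle\mu f,g\rangle$. If $|c|\ge2$, pairing with $f$ gives $\|f\|\lesssim\cR$, which suffices. Let $|c|\le2$, and set
\[
\rho=|1-c^2|^{1/2}+\ell,\qquad d=(\nu/\rho)^{1/3},\qquad\beta=\rho d=\nu d^{-2}.
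\]
Then $d^2\le\ell^2\le\beta\le\rho^2$. Observe that
\[
\|f\|_*^2-\|Hf\|_*^2\ge\|\sin y\,\mu f\|^2+\langle\mu(1-\mu)f,f\rangle,
\]
and that the left side equals $(1-c^2)\|f\|_*^2-\langle(H-c)f,(H+c)f\rangle_*$. It follows that
\begin{equation}\label{loc}
\|\sin y\,f\|+\iota\|f\|_{-1}\lesssim\rho\|f\|+\cR\lesssim\rho\beta^{-1/2}\cR',\qquad\cR':=\cR+\beta^{1/2}\|f\|.
\end{equation}
Since $\varrho^{1/3}\lesssim\rho^{1/3}+\rho^{-2/3}|\sin y|$, we get $\nu^{1/6}\|\varrho^{1/3}f\|\lesssim\cR'$. Let $L\ge2$ be a large constant, fixed below.

\smallskip\noindent{\bf Case 1. $\rho\le L\ell$.} Integration by parts gives $\|f\|^2\lesssim\|\sin y\,f\|\|f\|_1$. With \eqref{loc} this yields $\rho\|f\|\lesssim\cR$, and the whole estimate follows from \eqref{loc}.

\smallskip\noindent{\bf Case 2. $\rho>L\ell$.} Let $J=(1-d^2\Delta)^{-1}$ and $q=\mu Jf$. Then $q$ satisfies the equation of Lemma \ref{lem:M}, with $Jh$ in place of $h$ and
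\[
G=J(G_0+G_1)+[\cos y,J]\mu f+[J,\sin y]h.
\]
From $[\cos y,J]=d^2J[\cos y,\Delta]J$ we get $\|[J,\sin y]\|\lesssim d$ and $\|[\cos y,J]g\|\lesssim d\|\sin y\,g\|+d^2\|g\|$. By \eqref{loc},
\[
\|G\|\lesssim\beta^{1/2}\cR',\qquad\|\sin y\,q\|+\rho\|q\|\lesssim\rho\beta^{-1/2}\cR'.
\]
Therefore $E\lesssim N\rho\,\cR'^2$ for every $N\ge C_0/\rho$. We make three choices of $N$.

First take $N=\varepsilon/d$, which is allowed if $\varepsilon L^{4/3}\ge C_0$. Since $\|f\|\lesssim\|\phi q\|+N^{-1}\|f\|_1$, we find $\beta^{1/2}\|f\|\lesssim\varepsilon^{1/2}\cR'+\varepsilon^{-1}\cR$. Fixing $\varepsilon$ small and then $L$, we obtain $\cR'\lesssim\cR$.

Next, $N=C_0/\rho$ gives $\iota\|q\|_{-1}\lesssim E^{1/2}\lesssim\cR$. Also $\|(1-J)f\|_{-1}\le d^2\|f\|_1\le\cR$. Hence $\iota\|f\|_{-1}\lesssim\cR$.

Last, $N=C_0\sigma/\rho\ge\sigma$ gives $\sigma\|\sin y\,q\|_{-1}^2\le\sigma^{-1}E\lesssim\cR^2$. The difference
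\[
\sin y\,(f-q)=(1-J)\sin y\,f+[J,\sin y]f+\sin y\,(1-\mu)Jf
\]
contributes at most $C(d^{1/2}\|\sin y\,f\|+d\|f\|+\iota\|f\|_{-1})\lesssim\cR$.
\end{proof}

\section{The linearized equations near a streak}

Let $u(t,y,z)$ and a divergence-free field $b=(0,b_2,b_3)(t,y,z)$ be given, possibly complex valued. Put $U=\cos y+u$ and $\bar U=Ue_1+b$. We study
\begin{equation}\label{LNS}
\pa_tv-\nu\Delta v+\mathbb P(\bar U\cdot\na v+v\cdot\na\bar U)=F,\qquad\dv v=\dv F=0.
\end{equation}
We call $(u,b)$ \emph{$K$-admissible} if $K\le\nu^{-1/200}$ and, at all times,
\[
\|u\|_{H^{15/4}}\le K\nu^{1/2},\qquad\|b\|_{H^{9/4}}+\|(\pa_t-\nu\Delta)u\|_{W^{1,\infty}}\le\nu^{4/3}.
\]
We work on a mode $e^{ikx}$ with $k\in k_f^{-1}\mathbb N$, $k>0$. From now on
\begin{gather*}
\sigma=(k^2-\pa_z^2)^{1/2},\qquad\Delta=\pa_y^2-\sigma^2,\qquad\cA=\pa_z\sigma^{-2},\qquad\Theta=k\sigma^{-1},\\
D=\pa_t+ikU-\nu\Delta,
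\end{gather*}
and $H^{\pm1}$ carry the norms $\|\cdot\|_{\pm1}$. On a time interval $(0,T)$ define
\begin{align*}
\|f\|_X&=\|f\|_{L^\infty L^2}+\nu^{1/2}\|f\|_{L^2H^1}+\nu^{1/6}\|\varrho^{1/3}f\|_{L^2L^2},\\
\|F\|_{\cN}&=\inf\big\{\nu^{-1/4}\|F'\|_{L^2L^2}+\nu^{-1/2}\|F''\|_{L^2H^{-1}}:F=F'+F''\big\},\\
\|F\|_{\cN'}&=\inf\big\{\|F'\|_{\cN}+k^{1/2}\|h\|_{L^2H^1}:F=F'+k\sin y\,h\big\}.
\end{align*}
Note that $\nu^{1/4}\|f\|_{L^2L^2}+\nu^{1/6}\|\sin y\,f\|_{L^2L^2}\lesssim\|f\|_X$. Constants do not depend on $T$ or $k$ unless we say so.

\subsection{Scalar equations}

\begin{proposition}\label{prop:sc}
Let $u$ be real with $|u|\le K_0\nu^{1/2}$, and let $\pa_tf+ikU\mu f-\nu\Delta f=F$. Then
\[
\|f\|_X+k^{1/2}\|\sin y\,f\|_{L^2H^{-1}}+\iota\|f\|_{L^2H^{-1}}\le C(K_0)\big(\|f(0)\|+\mathcal F\big),
\]
where $\mathcal F=\|F\|_{\cN}$ if $\iota=1$ and $\mathcal F=\|F\|_{\cN'}$ if $\iota=0$.
\end{proposition}

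\begin{proof}
Call the left side $\mathcal Y$, and let $e=\|f\|_{L^\infty L^2}+\nu^{1/2}\|f\|_{L^2H^1}$. Pairing with $\mu f$ gives $e^2\lesssim\|f(0)\|^2+\mathcal F\mathcal Y$.

Extend $f$ to $t>T$ by $\pa_tf+ikHf=\nu\Delta f$, and to $t<0$ by $\pa_tf+ikHf=-\nu\Delta f$. The extension satisfies $\nu^{1/2}\|f\|_{L^2H^1}\lesssim e$. Divide the equation by $k$ and take the Fourier transform in $(t,z)$. Apply Proposition \ref{prop:R} with $\nu'=A^2\nu$ in place of $\nu$, where $A\ge1$. Put the viscous term in $G_1$ and $u\mu f$ in $G_0$. By Plancherel's theorem,
\[
\mathcal Y+\nu'^{1/4}\|f\|_{L^2L^2}\lesssim Ae+\mathcal F+K_0A^{-1}\nu'^{1/4}\|f\|_{L^2L^2}.
\]
The last term is absorbed if $A=C(1+K_0)$. Combining the two inequalities finishes the proof.
\end{proof}

\subsection{Good unknowns}
We look for a solution of \eqref{LNS} in the form
\begin{equation}\label{ans}
v_2=w-u_z\chi+g_2,\qquad v_3=\cA w_y+U_y\chi+g_3,\qquad ikv_1=-\pa_yv_2-\pa_zv_3.
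\end{equation}
The unknown is
\[
Z=(f,\xi,Z_3,Z_4)=\big(\Delta w,\ \sigma\chi,\ \nu^{-17/24}kg_2,\ \ell^{-1}\sigma g_3\big),
\]
with values in $\cH=(L^2)^4$. Let $B=-b\cdot\na v-v\cdot\na b$. The quantities $B_2$, $B_3$ and $\dv B=-2\sum_{i,j\ge2}\pa_ib_j\pa_jv_i$ involve only $v_\perp=(v_2,v_3)$. Set
\[
\Phi=-iku_z\cA w,\quad r=2ik(U_yg_2+u_zg_3)-\dv B,\quad\mathcal T(a)=ik\sigma(\cA a_z\cA+[a,\cA]).
\]
We impose the linear parabolic system
\begin{equation}\label{sys}
\begin{aligned}
Df+ikUw&=R_1+F^1,& D\xi+ik\sigma\cA w&=R_2+F^2,\\
DZ_3&=R_3+F^3,\qquad& DZ_4+\nu\ell^{-1}[\Delta,\sin y]\xi&=R_4+W+F^4,
\end{aligned}
\end{equation}
where
\begin{align*}
R_1&=ik(u+u_{yy}-u_{zz})w-2iku_zw_z+\Delta\Phi+\pa_y(2iku_z\cA w_y+r),\\
R_2&=ik[u,\sigma]\chi,\qquad R_3=\nu^{-17/24}k\big([D,u_z]\chi+B_2\big),\\
R_4&=\ell^{-1}\big(ik[u,\sigma]g_3+\sigma(B_3-[D,u_y]\chi-\cA r)\big),\\
W&=\ell^{-1}\big(\mathcal T(u_y)w-\mathcal T(u)w_y\big).
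\end{align*}
We write $\mathbf F=(F^1,\dots,F^4)$ and
\[
\cX=\|Z\|_X+\|w\|_{L^2H^1},\qquad|||\mathbf F|||=\|F^1\|_{\cN}+\sum_{j\ge2}\|F^j\|_{\cN'}.
\]

\begin{lemma}\label{lem:lift}
If $Z$ solves \eqref{sys} with $\mathbf F=(\Delta F_2,0,0,i\ell^{-1}\Theta(\pa_zF_1-ikF_3))$, then \eqref{ans} solves \eqref{LNS}. Any datum $v(0)$ is represented by $Z(0)=(\Delta v_2,0,0,i\ell^{-1}\Theta\omega_2)(0)$.
\end{lemma}

\begin{proof}
Let $\tilde r=2iku_z\cA w_y+r$, and define $p$ by $\Delta p=-2ikU_yw-\tilde r$. Since $\chi$ cancels, this is the pressure equation $\Delta p=-2ik(U_yv_2+U_zv_3)+\dv B$.

The first equation of \eqref{sys} is $\Delta$ applied to $Dw+p_y=\Phi+F_2$. The next two say that $D\chi=-ik\cA w$ and $Dg_2=[D,u_z]\chi+B_2$. Hence $Dv_2+p_y=B_2+F_2$. Differentiating the equation for $w$, we also get
\[
Dw_y=\pa_y(\Phi+F_2)-\sigma^2p+ikU_yw+\tilde r.
\]
For divergence-free $F$ we have $F_3-\cA\pa_yF_2=ik\sigma^{-2}(\pa_zF_1-ikF_3)$. So the last equation of \eqref{sys} reads
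\[
Dg_3=B_3+F_3-\cA\big(\pa_y(\Phi+F_2)+\tilde r\big)-ik[u,\cA]w_y+ik[u_y,\cA]w-[D,U_y]\chi.
\]
Together these give $Dv_3+p_z=B_3+F_3$. The equation for $v_1$ follows from incompressibility and the pressure equation. The last assertion is the identity $v_3-\cA\pa_yv_2=ik\sigma^{-2}\omega_2$.
\end{proof}

We will use the following bounds for $a=a(z)$. They follow by Fourier series from the Lipschitz bounds for the symbols of $\sigma$ and $\sigma\cA$:
\begin{equation}\label{comm}
\begin{gathered}
\|\sigma(ag)\|\lesssim\|a\|_{H^1}\|\sigma g\|,\qquad\|[a,\sigma]g\|\lesssim\|a\|_{H^2}\|g\|,\\
k\|[a,\sigma\cA]g\|+k\|\sigma[a,\cA]g\|\lesssim\|a\|_{H^2}\|\Theta g\|.
\end{gathered}
\end{equation}
Moreover, $\|u\|_{H^{15/4}}$ controls $\pa^\alpha u$ in $L^\infty_yH^{3-|\alpha|}_z$ for $|\alpha|\le3$. For admissible $(u,b)$, formula \eqref{ans} gives
\begin{equation}\label{vZ}
\nu^{1/4}\big(\|\sigma v_\perp\|_{L^2L^2}+\|kv_2\|_{L^2H^1}\big)+\nu^{1/2}\|v_\perp\|_{L^2H^1}\lesssim\cX.
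\end{equation}

\begin{lemma}\label{lem:tri}
Let $u$ be real with $\|u\|_{H^{15/4}}\le K_0\nu^{1/2}$, and delete the terms $R_j$ and $W$ from \eqref{sys}. Then, with constants depending on $K_0$,
\[
\|w\|_{L^2H^1}\lesssim\|Z(0)\|+\|F^1\|_{\cN},\qquad\cX\lesssim\|Z(0)\|+|||\mathbf F|||.
\]
\end{lemma}

\begin{proof}
Proposition \ref{prop:sc} applies directly to $f$ and $Z_3$. The function $\tilde\xi=\xi-\cos y\,\sigma\cA f$ solves
\begin{align*}
D\tilde\xi={}&-ik\sin^2y\,\sigma\cA w+F^2-\cos y\,\sigma\cA(F^1-ikuw)\\
&-ik\cos y\,[u,\sigma\cA]f+\nu[\Delta,\cos y]\sigma\cA f.
\end{align*}
The $\cN'$ norm of the first term is at most
\[
k^{1/2}\|\sin y\,w\|_{L^2H^1}\lesssim k^{1/2}\|\sin y\,f\|_{L^2H^{-1}}+\|f\|_{L^2H^{-1}}.
\]
By \eqref{comm}, the terms containing $u$ or $\nu$ are $O(\|f\|_X)$ in $\cN$. This controls $\xi$. Finally, $\|\nu\ell^{-1}[\Delta,\sin y]\xi\|_{\cN}\lesssim\|\xi\|_X$, which controls $Z_4$.
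\end{proof}

\begin{lemma}\label{lem:terms}
If $(u,b)$ is $K$-admissible, then $\|W\|_{\cN}\lesssim K\|w\|_{L^2H^1}$ and
\[
\sum_j\|R_j\|_{\cN}\lesssim K\nu^{1/4}\|\Theta Z\|_{L^2L^2}+(1+K)\nu^{1/24}\cX.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{comm}. The terms of $R_1$ other than $r_y$ have $L^2$ norm $O(K\nu^{1/2}\|\Theta f\|)$. The two commutators with $\sigma$ have $L^2$ norm $O(K\nu^{1/2}\|\Theta Z\|)$. In both $R_1$ and $R_4$, the term $r$ costs $\nu^{-1/2}\|r\|_{L^2L^2}$, and $\nu^{-1/2}\|ku_zg_3\|\lesssim K\nu^{1/4}\|\Theta Z_4\|$.

For the other terms we use \eqref{vZ} and $[D,a]\chi=((\pa_t-\nu\Delta)a)\chi-2\nu\na a\cdot\na\chi$. Their costs, as multiples of $\cX$, are as follows:
\[
\begin{array}{ll}
kU_yg_2\text{ in }r:&\nu^{-1/2}\nu^{17/24}(\nu^{-1/6}+K\nu^{1/4}),\\
\dv B\text{ in }r:&\nu^{-1/2}\nu^{4/3}\nu^{-1/2},\\
R_3,\text{ measured in }L^2:&\nu^{-1/4}\nu^{-17/24}(K\nu+\nu^{4/3}\nu^{-1/4}),\\
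\ell^{-1}\sigma\big(B_3-((\pa_t-\nu\Delta)u_y)\chi\big),\text{ in }H^{-1}:&\nu^{-3/4}\nu^{4/3}\nu^{-1/2},\\
\nu\ell^{-1}\sigma(\na u_y\cdot\na\chi),\text{ in }L^2:&K\nu^{1/2}.
\end{array}
\]
Each is $O((1+K)\nu^{1/24})$.
\end{proof}

\subsection{Space-time estimates}
Let $(u,b)$ be real and $K$-admissible with $K\le K_0$. We apply Lemma \ref{lem:tri} first to $w$, which controls $W$, and then to $Z$. This gives
\begin{equation}\label{main}
\cX\le C(K_0)\big(\|Z(0)\|+|||\mathbf F|||+K\nu^{1/4}\|\Theta Z\|_{L^2L^2}\big).
\end{equation}

\begin{proposition}\label{prop:lin}
Let $(u,b)$ be real and $K$-admissible, and let $v$ solve \eqref{LNS} on $\Omega$. Then
\[
\|e^{-\Gamma t}v\|_{L^2H^2}+\nu^{1/2}\|e^{-\Gamma t}v\|_{L^\infty H^2}\le C\nu^{-17/12}\big(\|v(0)\|_{H^2}+\|e^{-\Gamma t}F\|_{L^2H^1}\big)
\]
in each of the following cases.
\begin{itemize}
\item[(a)] $P_0v=0$, $K\le c_1$ and $\Gamma=-c_1\nu^{1/2}$, where $c_1>0$ is a small constant.
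\item[(b)] $K\le K_0$ and $\Gamma=C_1\nu^{1/2}$, where $C$ and $C_1$ depend on $K_0$.
\end{itemize}
\end{proposition}

\begin{proof}
Put the weight $e^{-\Gamma t}$ in all space-time norms, and call the bracket $\mathcal E$. Consider first a mode $k>0$. In case (a), both the last term of \eqref{main} and the forcing $\Gamma Z$ created by the weight are absorbed. In case (b), the last term is absorbed on intervals of length $\varepsilon\nu^{-1/2}$, and we sum over such intervals. In both cases Lemma \ref{lem:lift} gives $\cX\lesssim\nu^{-1/2}\mathcal E$. By \eqref{vZ} and incompressibility,
\[
\|kv\|_{L^2L^2}+\|v_2\|_{L^2H^1}+\nu^{1/2}\|v_3\|_{L^2H^1}\lesssim A:=\nu^{-3/4}\mathcal E.
\]
Pair \eqref{LNS} with $-\Delta v$. The terms containing $b$ are absorbed by the dissipation, and
\[
\nu\|v\|_{L^2H^2}^2\lesssim\mathcal E^2+A\|v\|_{L^2H^1}+\nu^{1/2}\|v\|_{L^2H^1}^2.
\]
Since $\|v\|_{L^2H^1}^2\lesssim A\|v\|_{L^2H^2}$, we get $\|v\|_{L^2H^2}\lesssim\nu^{-2/3}A=\nu^{-17/12}\mathcal E$. We then sum the squares over $k$.

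For the zero mode in case (b), the inverse of $\pa_t+\Gamma-\nu\Delta$ has norm $O(\nu^{-3/4})$ from $L^2H^1$ to $L^2H^2$, and norm $O(\nu^{-1/2})$ on $L^2H^2$. The terms containing $b$ are again absorbed. Thus $\|P_0v_\perp\|_{L^2H^2}\lesssim\nu^{-3/4}\mathcal E$, and then $\|P_0v_1\|_{L^2H^2}\lesssim\nu^{-5/4}\mathcal E$.

The $L^\infty H^2$ bound follows from the heat estimate, with all other terms regarded as a forcing in $L^2H^1$.
\end{proof}

\subsection{Dependence on the streak}
For fixed $k$, only the values of the streak on the critical lines matter to leading order. Let
\[
\kappa(u)=\nu^{-1/2}\sup_t\max_{y\in\{0,\pi\}}\|u(t,y,\cdot)\|_{H^2_z}.
\]
Fix $k$ and $T_0>0$; constants may now depend on them. Let $S(u,b)$ be the solution map of \eqref{sys} on $\cH$, with $\mathbf F=0$, over a time interval of length $T_0\nu^{-1/2}$. Let $u_*=\nu^{1/2}a(z)$, where $a$ is a fixed smooth real function.

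\begin{proposition}\label{prop:pert}
Let $(u,b)$ be admissible, possibly complex, with $\|u\|_{H^6}\le\nu^{1/2-1/200}$. Then
\[
\log\|S(u,b)\|\le C(1+\kappa(u))^5.
\]
If also $\kappa(u-u_*)\le1$, then $\|S(u,b)-S(u_*,0)\|\le C(\kappa(u-u_*)+\nu^{1/100})$.
\end{proposition}

\begin{proof}
Write $\kappa=\kappa(u)$ and $\delta=\nu^{1/2-1/200}$. We claim that
\begin{align}
\|uZ\|_{\cN}+\|uw\|_{\cN}+\sum\|R_j\|_{\cN}&\lesssim\kappa\nu^{1/4}\|Z\|_{L^2L^2}+\nu^{1/100}\cX,\label{p1}\\
\|W\|_{\cN'}&\lesssim\kappa\|w\|_{L^2H^1}+\nu^{1/100}\cX.\label{p2}
\end{align}
We have $\|u(t,y,\cdot)\|_{H^2_z}\lesssim\kappa\nu^{1/2}+\delta|\sin y|$. Consider the terms $uZ$, $u_z\cA f$, $u_zg_3$ and the commutators with $\sigma$. They contain no $y$-derivative of $u$, so they cost at most
\[
\kappa\nu^{1/4}\|Z\|_{L^2L^2}+\nu^{-1/4}\delta\nu^{-1/6}\cX.
\]
After writing $w_{yy}=f+\sigma^2w$, the remaining terms of $R_1-r_y$, as well as $uw$, are $O(\delta\|w\|_1)$ in $L^2$. They cost $\nu^{-1/4}\delta\cX$. All other terms are in the table in the proof of Lemma \ref{lem:terms}. This proves \eqref{p1}.

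For \eqref{p2}, split $W$ by a smooth cutoff at $|\sin y|\sim\varepsilon=\nu^{1/30}$. The inner part has $L^2$ norm at most $C\ell^{-1}(\kappa\nu^{1/2}+\delta\varepsilon^{1/2})\|w\|_1$. The outer part equals $k\sin y\,h$, where
\[
\|h\|_1\lesssim\ell^{-1}\delta\varepsilon^{-2}\big(\|\sin y\,f\|+\|w\|_1\big).
\]
Apart from $\kappa\|w\|_{L^2H^1}$, both parts cost $O(\nu^{1/60-1/200}\cX)$. This proves \eqref{p2}.

Now move all terms containing $u$ to the right side, and apply Lemma \ref{lem:tri} with zero streak. We obtain
\[
\cX\lesssim(1+\kappa)\big(\|Z(0)\|+\kappa\nu^{1/4}\|Z\|_{L^2L^2}+\nu^{1/100}\cX\big).
\]
Since $\kappa\lesssim\nu^{-1/200}$, this gives $\cX\lesssim(1+\kappa)\|Z(0)\|$ on intervals of length $c(1+\kappa)^{-4}\nu^{-1/2}$. Iteration proves the first assertion.

Except for the terms containing $B$, which are small by the table, \eqref{sys} is affine in $u$. So the difference of the two solutions solves the system for $(u_*,0)$, with a forcing estimated by \eqref{p1} and \eqref{p2} for $u-u_*$. The second assertion follows from \eqref{main}, applied on intervals of length $c\nu^{-1/2}$.
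\end{proof}

\section{Nonlinear stability threshold}

Let $\epsilon=\|V_0\|_{H^2}$. We use the following a priori estimate of Li, Wei and Zhang, rescaled to our domain. It is Theorem 6.10 in the arXiv version of \cite{LWZ}, with $\gamma=\nu$.

\begin{proposition}[\cite{LWZ}]\label{prop:LWZ}
There are $\varepsilon_1,c',C>0$ such that the following holds for small $\nu$. For a solution $V\in C([0,T];H^2)\cap L^2H^3$, let $M_1=\|V\|_{L^\infty H^2}$ and
\[
M_0=\sup_{t\le T}\Big(\|v_2\|_{H^2}+\|P_0v_3\|_{H^1}+e^{c'\nu^{1/2}t}\big(\|\Delta(v_2)_{\neq}\|+\|\pa_x\omega_2\|\big)\Big).
\]
If $M_0<\varepsilon_1\nu$ and $M_1<\varepsilon_1\nu^{3/4}$, then $M_0\le C\epsilon$ and
\[
\|e^{c'\nu^{1/2}t}\Delta V_{\neq}\|_{L^\infty L^2}+\nu^{1/4}\|e^{c'\nu^{1/2}t}\Delta V_{\neq}\|_{L^2L^2}+\|\Delta P_0v_3\|_{L^\infty L^2}\le C\nu^{-3/4}\epsilon.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:S}]
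Write $P_0V=ue_1+b$ and $Q=P_0(V_{\neq}\cdot\na V_{\neq})$. Then
\begin{equation}\label{zero}
(\pa_t-\nu\Delta)b=-\mathbb P(b\cdot\na b+Q_\perp),\qquad(\pa_t-\nu\Delta)u=\sin y\,b_2-b\cdot\na u-Q_1.
\end{equation}
Both right sides have mean zero, because $\int b_2\,dz$ does not depend on $y$.

\smallskip\noindent{\bf Step 1. The interval $[0,T_1]$, where $T_1=\nu^{-3/4}$.}
While the hypotheses of Proposition \ref{prop:LWZ} hold, the $H^2$ energy estimate for $u$ gives
\begin{align*}
\|u\|_{L^\infty H^2}+\nu^{1/2}\|\na u\|_{L^2H^2}\lesssim{}&(1+T_1)\epsilon+\nu^{-1/2}M_0\|\na u\|_{L^2H^2}\\
&+\nu^{-1/2}M_1\|V_{\neq}\|_{L^2H^2}.
\end{align*}
The second term is absorbed since $M_0\lesssim\epsilon\ll\nu$. The third is $O(\nu^{-3/4}\epsilon)$. Thus $M_1\lesssim\nu^{-3/4}\epsilon\le c\nu^{3/4}$. For small $c$ this improves the hypotheses. By continuity they hold up to $T_1$, and so does the theorem.

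\smallskip\noindent{\bf Step 2. The zero mode at later times.}
Let $c_0=\frac12\min(c',c_1)$. Assume that on $[T_1/2,T]$
\begin{equation}\label{boot}
\|V\|_{H^2}\le1,\qquad\|V_{\neq}(t)\|_{H^2}\le\epsilon e^{-c_0\nu^{1/2}t}.
\end{equation}
By Step 1 this holds, with room to spare, for $T=T_1$. Parabolic smoothing gives $\|V(t)\|_{H^6}\le\nu^{-C}$ for $1\le t\le T$. Hence on $[T_1/2,T]$
\[
\|Q\|_{H^3}\lesssim\|V_{\neq}\|_{H^2}\|V\|_{H^6}\le\nu^{10}\epsilon.
\]

Put $\tau=\min(\nu(t-T_1/2),1)$. We have $\|b(T_1/2)\|_{H^1}\lesssim\epsilon\ll\nu$ and $\|b\cdot\na b\|_{H^{1/2}}\lesssim\|b\|_{H^{5/4}}\|b\|_{H^{3/2}}$. The usual small data iteration of Duhamel's formula therefore gives
\[
\|b\|_{H^s}\lesssim\epsilon\tau^{(1-s)/2}\qquad(1\le s\le\tfrac94).
\]
It also shows that $b$ differs from the heat evolution of $b(T_1/2)$ by $O(\nu^{1/2}\epsilon\tau^{-1/2})$ in $H^2$. For $t\ge3T_1/4$ we have $\tau\gtrsim\nu^{1/4}$, so
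\[
\|b\|_{H^1}+\|b_2\|_{H^2}\lesssim\epsilon,\qquad\|b\|_{H^{9/4}}\lesssim\nu^{-5/32}\epsilon\ll\nu^{4/3}.
\]

Now apply Duhamel's formula to $u$ from the time $3T_1/4$, treating the datum and the source separately. The drift is perturbative, since $\|b\cdot\na u\|_{H^2}\lesssim\nu^{4/3}\|u\|_{H^3}$. We get $\|u\|_{H^2}\lesssim\nu^{-1}\epsilon$ and, for $t\ge T_1$,
\[
\|u\|_{H^{15/4}}\lesssim(\nu T_1)^{-7/8}\nu^{-3/4}\epsilon+\nu^{-1}\epsilon\lesssim\nu^{-1}\epsilon.
\]
By \eqref{zero}, the pair $(u,b)$ is $c_1$-admissible on $[T_1,T]$ if $c$ is small.

\smallskip\noindent{\bf Step 3. The nonzero modes at later times.}
The field $V_{\neq}$ solves \eqref{LNS} with $F=-\mathbb P(V_{\neq}\cdot\na V_{\neq})_{\neq}$, and $\|F\|_{H^1}\lesssim\|V_{\neq}\|_{H^2}^2$. By \eqref{boot}, this forcing is absorbed in Proposition \ref{prop:lin}(a). Hence
\[
\|V_{\neq}(t)\|_{H^2}\le\nu^{-3}\epsilon\,e^{-c'\nu^{1/2}T_1}e^{-c_1\nu^{1/2}(t-T_1)}\le\tfrac12\epsilon e^{-c_0\nu^{1/2}t}.
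\]
Together with Step 2 this improves \eqref{boot}. So the solution is global, and the stated bounds hold.
\end{proof}

\section{Linear instability of the streak}

In this section $k=k_f^{-1}$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:inner}
There are a real profile $a(z)=K_*\cos mz$ with $m\in k_f^{-1}\mathbb N$, a number $\lambda$ with $\Re\lambda>0$, and smooth functions $\sv_j(Y,z)$ and $P(z)$ on $\R\times\T_{2\pi k_f}$, such that
\[
\sD\sv_1-Y\sv_2+a'\sv_3+ikP=0,\qquad\sD\sv_3+P'=0,\qquad ik\sv_1+\pa_Y\sv_2+\pa_z\sv_3=0,
\]
where $\sD=\lambda+ik(a-Y^2/2)-\pa_Y^2$. Moreover $\pa_Y\sv_3\not\equiv0$, and $\pa_z^i\pa_Y^j\sv=O(|Y|^{-1-j})$ for all $i,j$.
\end{lemma}

Set $u_*=\nu^{1/2}a$. Choose $\varphi\in\pa_YC_c^\infty(\R\times\T_{2\pi k_f})$ with $\langle\sv_3,\varphi\rangle=1$, and define
\[
\Lambda_uZ=\ell^{-1}\big\langle\cA w_y+U_y\chi+g_3,\ \ell^{-1/2}\varphi(y/\ell,z)\big\rangle.
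\]
This tests the velocity component $v_3$ represented by $Z$. Since $\varphi$ is a $Y$-derivative, $\Lambda_*:=\Lambda_{u_*}$ is bounded on $\cH$ uniformly in $\nu$. For the streaks of Proposition \ref{prop:pert}, $\|\Lambda_u-\Lambda_*\|\lesssim\nu^{1/5}$.

\subsection{The frozen streak}

\begin{lemma}\label{lem:quasi}
There is $C$ with the following property. For each $T'>0$ and all $\nu$ small enough in terms of $T'$, the system \eqref{sys} for $(u_*,0)$, with $\mathbf F=0$, has a solution with
\[
\|Z(0)\|\le C,\qquad|\Lambda_*Z(T'\nu^{-1/2})|\ge\tfrac12e^{T'\Re\lambda}.
\]
\end{lemma}

\begin{proof}
For this streak, the forcing that a divergence-free field $v$ produces in \eqref{LNS} satisfies
\begin{align*}
\Delta F_2&=D\Delta v_2+ik(\cos y+u_*'')v_2+2iku_*'(\pa_zv_2-\pa_yv_3),\\
\pa_zF_1-ikF_3&=D\omega_2-\sin y\,\pa_zv_2-u_*'\pa_yv_2+u_*''v_3.
\end{align*}
Let $\mathsf w=\pa_z\sv_1-ik\sv_3$. Eliminating $P$ in Lemma \ref{lem:inner} gives
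\[
\sD\pa_Y^2\sv_2+ik\sv_2-2ika'\pa_Y\sv_3=0,\qquad\sD\mathsf w-Y\pa_z\sv_2-a'\pa_Y\sv_2+a''\sv_3=0.
\]
Let $Y=y/\ell$, and let $\vartheta$ be a smooth cutoff equal to $1$ on $[-1,1]$. Define a divergence-free field $v$ by
\[
(v_2,\omega_2)=e^{(\lambda\nu^{1/2}-ik)t}\,\vartheta(Y/R)\,\big(\ell^{3/2}\sv_2,\ \ell^{1/2}\mathsf w\big).
\]
For fixed $R$, as $\nu\to0$, the leading terms of the two residuals cancel up to cutoff errors. In the variable $Y$ these errors are $O(R^{-1})$ and are supported where $|Y|\sim R$. Hence, for $t\le T'\nu^{-1/2}$,
\[
\ell^{-2}\|\Delta F_2\|+\ell^{-3}\|\pa_zF_1-ikF_3\|\le C(T')R^{-1/2}+o(1).
\]
The same bound then holds for $|||\mathbf F|||$. Let $Z$ represent $v$ as in Lemma \ref{lem:lift}. Its datum is bounded independently of $R$, and $|\Lambda_*Z(t)|=e^{\nu^{1/2}t\Re\lambda}$ for large $R$. By \eqref{main}, removing $\mathbf F$ changes $Z$ by at most $C(T')|||\mathbf F|||$. Take $R$ large and then $\nu$ small.
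\end{proof}

\begin{proposition}\label{prop:dich}
There are $T_0,c,C>0$ such that, for small $\nu$, the operator $S_*=S(u_*,0)$ has an invariant splitting $\cH=\cH_+\oplus\cH_-$ with these properties.
\begin{itemize}
\item[(i)] $\dim\cH_+\le C$, and some $x_0\in\cH_+$ satisfies $\Lambda_*x_0=1$ and $\|x_0\|\le C$.
\item[(ii)] There are $r\in[2,C]$ and a norm $|x|=\max(|x_+|,|x_-|)$, uniformly equivalent to $\|x\|$, such that $|S_*x_+|\ge(r+c)|x_+|$ and $|S_*x_-|\le(r-c)|x_-|$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1. Compactness.} Fix $T_0$, and consider all solutions on $(0,T_0\nu^{-1/2})$ with $\cX\le1$, for all small $\nu$. Take a smooth partition of unity $\vartheta_0+\vartheta_\pi=1$, where each $\vartheta_{y_0}$ vanishes near the other critical line. For $y_0\in\{0,\pi\}$ set
\[
\tilde Z(\tau,Y,z)=\ell^{1/2}e^{ikt\cos y_0}(\vartheta_{y_0}Z)(t,y_0+\ell Y,z),\qquad\tau=\nu^{1/2}t,
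\]
extended by zero to $Y\in\R$. By the definition of $X$, the functions $\pa_Y\tilde Z$ and $(1+|Y|)^{1/3}\tilde Z$ are bounded in $L^2_{\tau,Y,z}$. So $\Theta\tilde Z$ is bounded in $L^2_\tau$ with values in a space compactly embedded in $L^2_{Y,z}$.

Next let $\psi\in\pa_YC_c^\infty$; such functions are dense in $L^2_{Y,z}$. Put $\psi_\ell=\ell^{-1/2}\psi((y-y_0)/\ell,z)$. By Lemma \ref{lem:terms}, the expression $(\pa_t+ik\cos y-\nu\Delta)Z$ is the sum of a term bounded in $\cN$ and the terms $-ik\cos y\,w$ and $-ik\sigma\cA w$. We have
\[
|\langle w,\psi_\ell\rangle|\lesssim\ell\|w\|_1,\qquad\|(\cos y-\cos y_0)\psi_\ell\|\lesssim\ell^2.
\]
Therefore $\langle\Theta\tilde Z,\psi\rangle$ is bounded in $H^1(0,T_0)$. It follows that the functions $\Theta\tilde Z$ form a precompact subset of $L^2_{\tau,Y,z}$.

This set is approximated to any accuracy $\varepsilon$ by a projection of finite rank. Consequently $\nu^{1/4}\|\Theta Z\|_{L^2L^2}\le\varepsilon\cX$ for all data in a closed subspace of $\cH$ whose codimension is bounded independently of $\nu$. By \eqref{main}, $\|S_*x\|\le C_2\|x\|$ on this subspace, where $C_2\ge1$ does not depend on $T_0$. Fix $T_0$ so that $e^{T_0\Re\lambda}\ge4C_2$. We have shown that
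\[
S_*=E+\mathcal K,\qquad\|E\|\le C_2,\qquad\|\mathcal K\|+\operatorname{rank}\mathcal K\le C.
\]

\smallskip\noindent{\bf Step 2. The splitting.} On $|\mathsf z|>\frac32C_2$, the functions $d(\mathsf z)=\det(I-(\mathsf z-E)^{-1}\mathcal K)$ are holomorphic, uniformly bounded, and equal to $1$ at infinity. Moreover $\|(\mathsf z-S_*)^{-1}\|\le C/|d(\mathsf z)|$. They form a normal family, no limit of which vanishes identically. So for each $\nu$ there is $r\in[2C_2,3C_2]$ such that $|d|\ge c$ on $|\mathsf z|=r$ and $d$ has at most $C$ zeros outside this circle.

Let $\cH_+$ and $\cH_-$ be the spectral subspaces for the outside and the inside of the circle. The resolvent is uniformly bounded on an annulus of fixed width. Cauchy's formula then bounds the powers of $S_*$ on $\cH_-$ and of $S_*^{-1}$ on $\cH_+$, and the usual adapted norm gives (ii).

Finally apply Lemma \ref{lem:quasi} with $T'=jT_0$, and let $x=Z(0)$. Then $|\Lambda_*S_*^jx|\ge\frac12(4C_2)^j$, whereas $|\Lambda_*S_*^jx_-|\le C(3C_2)^j$. For a large fixed $j$, a multiple of $S_*^jx_+$ serves as $x_0$.
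\end{proof}

\subsection{Growth from the initial time}
Fix an integer $s\ge6$. Let $\zeta_1=500(s+4)$, and put
\[
\mathcal O=\{-\tfrac15<\Re\zeta<\zeta_1+2,\ |\operatorname{Im}\zeta|<1\},\qquad\mathcal I=[\zeta_1,\zeta_1+1].
\]
The following family is constructed in the appendix. In the statement, $\kappa$ is evaluated at the single time $t$.

\begin{lemma}\label{lem:fam}
Given $\varepsilon>0$, there is $\tau_0\in(0,1)$ such that the following holds for each $\tau_1\in(0,\tau_0)$ and small $\nu$. There are smooth $x$-independent solutions $u_\zeta e_1+b_\zeta$ of \eqref{NS} on $[0,\tau_0/\nu]$, holomorphic in $\zeta\in\mathcal O$, such that:
\begin{itemize}
\item[(i)] $(u_\zeta,b_\zeta)$ satisfies the hypotheses of Proposition \ref{prop:pert}, and each Sobolev norm of $u_\zeta(0)$ is bounded by a power of $\nu^{-1}$;
\item[(ii)] $\kappa(u_\zeta-u_*)\le\varepsilon$ if $\nu t\ge\tau_1$ or if $\zeta=0$;
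\item[(iii)] $\kappa(u_\zeta)\le C+C\big(\tau_1/(\nu t+\nu^{1/2})\big)^{1/10}$, with $C$ independent of $\tau_1$;
\item[(iv)] for $\zeta\in\mathcal I$ the solution is real, and
\[
\|u_\zeta(0)\|_{H^s}+\|b_\zeta\|_{L^\infty H^s}+\nu\|u_\zeta\|_{L^\infty H^s}\le C(\tau_1)\nu^{3/2}.
\]
\end{itemize}
\end{lemma}

\begin{proposition}\label{prop:grow}
For suitable $\varepsilon,\tau_1,c>0$ and small $\nu$, there are $\zeta\in\mathcal I$, a time $T\in[c/\nu,\tau_0/\nu]$, and a smooth real solution $v$ of \eqref{LNS} for $(u_\zeta,b_\zeta)$ with $F=0$, such that
\[
P_0v=0,\qquad\|v(0)\|_{H^s}=1,\qquad\|v(T)\|\ge e^{c\nu^{1/2}T}.
\]
\end{proposition}

\begin{proof}
Divide time into steps of length $T_0\nu^{-1/2}$. Let $T$ be the last step endpoint before $\tau_0/\nu$, and let $t_1$ be the first one after $\tau_1/\nu$. Denote by $S'_\zeta$ and $S''_\zeta$ the solution maps of \eqref{sys} over $[0,t_1]$ and $[t_1,T]$. Both are holomorphic in $\zeta$. By Proposition \ref{prop:pert} and Lemma \ref{lem:fam}(iii),
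\begin{equation}\label{early}
\log\|S'_\zeta\|\le C\sum_{1\le j\le C\tau_1\nu^{-1/2}}\Big(1+\Big(\frac{\tau_1}{j\nu^{1/2}}\Big)^{1/2}\Big)\le C\tau_1\nu^{-1/2}.
\end{equation}
Here and below, constants do not depend on $\tau_1$.

Let $\Lambda_\zeta=\Lambda_{u_\zeta(T)}$, $x_\zeta=x_0/\Lambda_\zeta x_0$, and $\Pi_\zeta x=x_++(\Lambda_\zeta x_-)x_\zeta$. Then $\Pi_\zeta$ is a projection onto $\cH_+$, and $\Lambda_\zeta\Pi_\zeta=\Lambda_\zeta$. Fix $\alpha\in(0,1)$ so small that $|\Pi_\zeta x|\ge\frac12|x|$ on the cone $\mathcal C_\alpha=\{|x_-|\le\alpha|x_+|\}$. By Proposition \ref{prop:dich}(ii), every $S$ close enough to $S_*$ preserves $\mathcal C_\alpha$ and $\mathcal C_{\alpha/2}$, and satisfies $|Sx|\ge2|x|$ on them. Choose $\varepsilon$ so that this applies to every step after $t_1$, and to every step when $\zeta=0$. This is possible by Proposition \ref{prop:pert} and Lemma \ref{lem:fam}(ii).

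The map $Q_\zeta=\Pi_\zeta S''_\zeta|_{\cH_+}$ is then invertible, with
\[
\|Q_\zeta^{-1}\|\le Ce^{-c(\tau_0-\tau_1)\nu^{-1/2}}.
\]
Set $L_\zeta=Q_\zeta^{-1}\Pi_\zeta S''_\zeta$. Since $\Pi_\zeta S''_\zeta(x-L_\zeta x)=0$, the vector $x-L_\zeta x$ is zero or lies outside $\mathcal C_\alpha$. Thus $|x_+-L_\zeta x|\le|x_-|/\alpha$. In particular, $L_\zeta$ is uniformly bounded, and $|L_\zeta x|\ge\frac12|x|$ on $\mathcal C_{\alpha/2}$.

Consider the holomorphic family $M_\zeta=L_\zeta S'_\zeta|_{\cH_+}$, and let $n=\dim\cH_+\le C$. By \eqref{early} and the cone property at $\zeta=0$,
\[
\|M_\zeta\|\le e^{C\tau_1\nu^{-1/2}}\quad(\zeta\in\mathcal O),\qquad|\det M_0|\ge2^{-n}.
\]
In $\mathcal O\setminus\mathcal I$, the harmonic measure of $\mathcal I$ seen from $0$ is a positive constant depending only on $s$. The two-constants theorem for $\log|\det M_\zeta|$ therefore gives a point $\zeta\in\mathcal I$ with $|\det M_\zeta|\ge e^{-C\tau_1\nu^{-1/2}}$. By Cramer's rule, $\|M_\zeta^{-1}\|\le e^{C\tau_1\nu^{-1/2}}$, with a larger $C$.

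Let $x=M_\zeta^{-1}Q_\zeta^{-1}x_\zeta$, and fix $\tau_1$ small in terms of $\tau_0$. Then
\[
\Lambda_\zeta S''_\zeta S'_\zeta x=1,\qquad\|x\|\le e^{-c\nu^{-1/2}}.
\]
Since $x\in\cH_+$, we can write $x=S_*x'$ with $\|x'\|\lesssim\|x\|$. For $(u_*,0)$, the system \eqref{sys} is a heat equation with terms of order at most one, whose smooth coefficients are polynomially bounded in $\nu^{-1}$. So $x$ is smooth, and $\|x\|_{H^{s+2}}\le\nu^{-C}\|x\|$.

The solution \eqref{ans} with $Z(0)=x$ thus satisfies $\|v(0)\|_{H^s}\le\nu^{-C}e^{-c\nu^{-1/2}}$ and $\|v_3(T)\|\gtrsim\ell$. Take the real part of $e^{ikx}v$ and normalize it.
\end{proof}

\section{Nonlinear instability}

\begin{proof}[Proof of Theorem \ref{thm:I}]
We may assume that $s\ge6$ is an integer. Let $\bar V=u_\zeta e_1+b_\zeta$ and $T$ be given by Proposition \ref{prop:grow}. Call the linear solution there $v^L$, and write its growth as $\|v^L(T)\|\ge e^{3\gamma T}$, where $\gamma=c\nu^{1/2}$. By Lemma \ref{lem:fam}(iv), Proposition \ref{prop:lin}(b) applies with some $\Gamma=C_1\nu^{1/2}$. Fix an integer $p\ge2$ with $(2p-1)\gamma\ge4\Gamma$. Let $\eta=c_2\nu^{17/12}$, with $c_2$ small in terms of $p$.

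Let $\bar V+v(t,\theta)$ be the solution with datum $\bar V(0)+\theta v^L(0)$. While it exists, $v$ is smooth in $\theta$ and solves \eqref{LNS} with $F=-\mathbb P(v\cdot\na v)$. Also $\pa_\theta v(t,0)=v^L(t)$. For $r>0$ put $r_t=re^{-\gamma t}$ and $I_t=[-r_t,r_t]$. Call $r$ \emph{good} if, for all $t\le T$ and $\theta\in I_t$, the solution exists at time $t$ and $\|v(t,\theta)\|_{H^2}\le\eta$. Every small $r$ is good.

\smallskip\noindent{\bf Step 1. A derivative bound.} Let $r$ be good, and set
\[
A(t)=\|\pa_\theta^pv(t)\|_{L^2(I_t;H^2)},\qquad A_0(t)=\eta r_t^{1/2-p}.
\]
The Gagliardo-Nirenberg inequality on $I_t$ gives
\[
\|\pa_\theta^jv\|_{L^{2p/j}(I_t;H^2)}\lesssim\eta^{1-j/p}(A+A_0)^{j/p}\qquad(0\le j\le p).
\]
Hence $\|\pa_\theta^pF\|_{L^2(I_t;H^1)}\lesssim\eta(A+A_0)$. The datum of $\pa_\theta^pv$ is zero. For each $\theta$, apply Proposition \ref{prop:lin}(b) to $\pa_\theta^pv$ on the interval $\{t'\le t:\theta\in I_{t'}\}$. Squaring and integrating in $\theta$, we get
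\[
\int_0^te^{-2\Gamma t'}A^2dt'+\nu e^{-2\Gamma t}A(t)^2\le Cc_2^2\int_0^te^{-2\Gamma t'}(A^2+A_0^2)\,dt'.
\]
By the choice of $c_2$ and $p$, this yields $A(t)\lesssim\nu^{-3/4}A_0(t)$. Sobolev's inequality on $I_t$ now gives
\begin{equation}\label{der}
\|\pa_\theta v(t,\theta)\|_{H^2}\le C\nu^{-3/4}\eta\,r_t^{-1}\le r_t^{-1}\qquad(\theta\in I_t).
\end{equation}

\smallskip\noindent{\bf Step 2. Escape.} At $(t,\theta)=(T,0)$, the bound \eqref{der} shows that every good $r$ is at most $e^{-2\gamma T}$. By continuous dependence in $H^2$ there is a largest good $r$. For this $r$ there are $t_*\le T$ and $\theta_*\in I_{t_*}$ with $\|v(t_*,\theta_*)\|_{H^2}=\eta$.

Take $V_0=\bar V(0)+\theta_*v^L(0)$, which has the required size, and write $v=v(\cdot,\theta_*)$. Proposition \ref{prop:lin}(b), with the nonlinear term absorbed, gives $\eta\le\nu^{-2}e^{\Gamma t_*-2\gamma T}$. Thus $t_*\ge c/\nu$.

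It remains to see that $v(t_*)$ is not carried by its zero mode. By \eqref{der}, $\|v(t)\|_{H^2}\le e^{-\gamma(t_*-t)}$ for $t\le t_*$. So $\|v(t_*-h)\|_{H^2}\le\nu^{10}$ for $h=10\gamma^{-1}|\log\nu|$. On $[t_*-h,t_*]$, the field $P_0v_\perp$ solves the heat equation with a forcing of size $O(\eta^2+\nu^{3/2}\eta)=O(\eta^2)$ in $H^1$. The equation for $P_0v_1$ has in addition the forcing $-P_0v_\perp\cdot\na U$. Therefore
\[
\|P_0v_\perp\|_{H^2}\lesssim(h/\nu)^{1/2}\eta^2,\qquad\|P_0v_1\|_{H^2}\lesssim h(h/\nu)^{1/2}\eta^2\lesssim\nu^{1/6}|\log\nu|^{3/2}\eta.
\]
We conclude that $\|V_{\neq}(t_*)\|_{H^2}=\|v_{\neq}(t_*)\|_{H^2}\ge\eta/2$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:inner}}
Let $\varkappa=-ik/2$ and $s=\lambda+ika(z)$, so that $\sD=s+\varkappa Y^2-\pa_Y^2$ and $\Re s>0$. For $\eta\ge0$, let $R$ be the decaying solution of
\[
\varkappa R''=(s+\eta^2)R,\qquad R'(0)=-\pi/\varkappa.
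\]
Put $\alpha=(k/2)^{1/4}e^{-i\pi/8}$ and $\hat s=s/\alpha^2$. Then $R$ is a multiple of the parabolic cylinder function $U(\hat s/2,\sqrt2\eta/\alpha)$. Its values at the origin \cite[\S12.2]{DLMF} and Stirling's formula give
\[
G:=-\frac{R(0)}{R'(0)}=\frac\alpha2\,\frac{\Gamma(\frac{\hat s+1}4)}{\Gamma(\frac{\hat s+3}4)},\qquad G^2=\frac\varkappa s\Big(1-\frac\varkappa{2s^2}+O(|s|^{-3})\Big).
\]
The function $r(Y)$ with Fourier transform $R(|\eta|)$ solves $\sD r=1$. Next define
\[
\Psi=\eta R'-R+\pi^{-1}R(0)(s\eta R-\varkappa R').
\]
Direct differentiation shows that
\begin{gather*}
\varkappa(\Psi''-2\Psi'/\eta)-(s+\eta^2)\Psi=2\eta^2R,\qquad\Psi=-\frac{\pi B(s)}{3\varkappa}\eta^3+O(\eta^4),\\
B(s):=\frac s\varkappa-\frac{G^2}{\varkappa^2}(s^2-\varkappa)=\frac3{2s}+O(|s|^{-2}).
\end{gather*}
Let $q(Y)$ be the function whose Fourier transform is odd and equals $-i\Psi/\eta^3$ for $\eta>0$. Then
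\[
-\sD\pa_Yq-ikYq=2r-B(s).
\]
Indeed, on the Fourier side this is the equation for $\Psi$ when $\eta\neq0$. The jump at the origin contributes the Dirac mass $6i\varkappa\hat q(0+)\delta=-2\pi B\delta$. Both transforms are smooth on each closed half-line and decay rapidly. So $r$ and $q$ have the required decay.

Now take $\sv_3=-P'r$ and $\sv_2=s'P'q$, and define $\sv_1$ by incompressibility. The remaining equation of Lemma \ref{lem:inner} is equivalent to
\[
-\sD\pa_Y\sv_2-ikY\sv_2+2s'\sv_3+P''-k^2P=0,
\]
that is, to $P''-B(s)s'P'-k^2P=0$. With $I=\exp(-\int^sB)$, this reads
\begin{equation}\label{ode}
(IP')'=k^2IP.
\end{equation}
A nonzero solution is not constant, so $\pa_Y\sv_3\not\equiv0$. It remains to find a periodic one.

Write $\lambda=kK_*\lambda'$, and use the variable $x=mz$. As $K_*\to\infty$, a suitable normalization of $I$ converges to $I_0=(\lambda'+i\cos x)^{-3/2}$, locally uniformly in $\Re\lambda'>0$. The monodromy matrix of \eqref{ode} over one period in $x$ has determinant $1$. For $I=I_0$ its trace is
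\[
2+\frac{k^2}{m^2}\int_0^{2\pi}I_0\,dx\int_0^{2\pi}I_0^{-1}dx+O(m^{-4}).
\]
For $\lambda'>0$ the second integral is real. It is negative near $0$, since $\cos\frac{3\pi}4<0$, and it is positive for large $\lambda'$. So the product of the two integrals has an isolated zero in $\Re\lambda'>0$. By Hurwitz's theorem, taking first $m$ and then $K_*$ large, the trace equals $2$ at some $\lambda'$ with $\Re\lambda'>0$. This gives a periodic solution. \qed

\subsection{Proof of Lemma \ref{lem:fam}}
We use the time $\tau=\nu t$. Let $\mathsf b(\tau,y)$ solve the heat equation, and let $(\pa_\tau-\pa_y^2)\mathsf u=\sin y\,\mathsf b$. Then
\begin{equation}\label{linfam}
u=u_*e^{-m^2\tau}\mathsf u,\qquad(b_2,b_3)=K_*\nu^{3/2}e^{-m^2\tau}\big(\mathsf b\cos mz,\,-m^{-1}\mathsf b_y\sin mz\big)
\end{equation}
solves the linear part of \eqref{zero}. All sums over $n$ below run over the odd positive integers.

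If $\mathsf b(0)=4n^2\sin ny$ and $\mathsf u(0)=0$, then $\mathsf u$ is $\pi$-periodic, and its value on the critical lines is
\[
c_n(\tau)=4n^2e^{-n^2\tau}\int_0^\tau e^{-\tau'}\sinh(2n\tau')\,d\tau'.
\]
We have $0\le c_n\lesssim\tau^2n^3e^{-n^2\tau/2}$ for $\tau\le1$. By Riemann sums, $\sum c_n(\tau)\to1$ as $\tau\to0$. Choose $\tau_0$ so that $e^{-m^2\tau}$ and $\sum c_n(\tau)$ are sufficiently close to $1$ on $(0,2\tau_0]$.

Let $(\mathsf b^\infty,\mathsf u^\infty)$ be the sum of these solutions over $n$, which is smooth for $\tau>0$. Put $n_1=\nu^{-1/(400(s+4))}$, $\tau_2=n_1^{-2}$ and $h=\mathsf u^\infty(\tau_2)$. The $j$-th Fourier coefficient of $\sin y\,\mathsf b^\infty$ is a difference of two consecutive values of $n^2e^{-n^2\tau}$, so it is $O((1+|j|)e^{-j^2\tau/8})$. Hence
\[
|\hat h_j|\lesssim\tau_2(1+|j|)e^{-j^2\tau_2/8},\qquad|e^{\tau\pa_y^2}h|\lesssim\frac{\tau_2}{\tau+\tau_2}\quad(\tau\le1).
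\]
Fix $n_0$ with $n_0^2\tau_1$ large, and take the data
\[
\mathsf b(0)=4\sum n^2e^{-n^2\tau_2}\min(1,n_0/n)^\zeta\sin ny,\qquad\mathsf u(0)=(n_0/n_1)^\zeta h.
\]
For $\zeta\in\mathcal O$ their $H^{s+1}$ norms are $O(n_1^{s+4})=O(\nu^{-1/400})$. Let $(u_\zeta,b_\zeta)$ be the solution of the nonlinear equations \eqref{zero}, with $Q=0$, having the same datum as \eqref{linfam}. Since $\|b\|_{H^s}/\nu\ll1$, Picard iteration in $H^s$ converges on $\tau\le1$ and is holomorphic in $\zeta$. It changes $u$ by $O(\nu^{1-1/200})$ and $b$ by $O(\nu^{2-1/200})$. This gives (i), and it suffices to check (ii) and (iii) for \eqref{linfam}.

On the critical lines,
\[
\mathsf u=\sum c_n(\tau)e^{-n^2\tau_2}\min(1,n_0/n)^\zeta+O\Big((n_1/n_0)^{1/5}\frac{\tau_2}{\tau+\tau_2}\Big).
\]
This is $O\big(1+(n_0^2(\tau+\tau_2))^{-1/10}\big)$, which gives (iii). For $\tau\ge\tau_1$ it differs from $\sum c_n(\tau)$ by at most
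\[
C\sum_{n>n_0}c_n(\tau)(n/n_0)^{1/5}+o(1),
\]
and this is small because $n_0^2\tau_1$ is large. For $\zeta=0$ we have exactly $\mathsf u(\tau)=\mathsf u^\infty(\tau+\tau_2)$, whose value on the critical lines is $\sum c_n(\tau+\tau_2)$. This proves (ii).

Finally, for $\zeta\in\mathcal I$ the data are real, $\|\mathsf b(0)\|_{H^{s+1}}\le C(n_0)$, and $\|\mathsf u(0)\|_{H^s}\le C(n_0)n_1^{s-\zeta_1}\le\nu$. This proves (iv). \qed

\end{document}
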